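\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist{itemsep=3pt, topsep=3pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Teich}{\mathcal{T}_{g,n}}
\newcommand{\Mod}{\mathrm{Mod}_{g,n}}
\newcommand{\ModD}{\mathcal{D}_{g,n}}
\newcommand{\bfm}{\boldsymbol{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
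\renewcommand{\Im}{\operatorname{Im}}

\title[Isoholonomic Leaves of Dilation Surfaces]{Isoholonomic Leaves in Moduli Spaces of Dilation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two marked dilation surfaces of genus $g\geq 2$ with Euclidean cone points, the same framing, and the same nontrivial linear holonomy can be deformed into one another without changing the holonomy. In genus two with one cone point we obtain this up to point-pushing.

We deduce that in every stratum the leaves of the isoholonomic foliation correspond to the orbits of a finite index subgroup of $\Sp(2g,\Z)$ on $\R^{2g}$. Every leaf is closed or dense in its component of the stratum, and the foliation is ergodic on each component.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{dilation structure} on a surface is an atlas of charts to $\C$ whose transition maps have the form $z\mapsto az+b$ with $a>0$. On a closed oriented surface $\Sigma$ of genus $g\geq 2$, such an atlas must have singularities. We fix a set $S=\{p_1,\dots,p_n\}\subset\Sigma$ and positive integers $\bfm=(m_1,\dots,m_n)$ with sum $2g-2$, and we ask that $p_i$ be a Euclidean cone point of angle $2\pi(m_i+1)$. Neither a scale nor a horizontal direction is part of the structure. The moduli space of these surfaces is the \emph{stratum} $\ModD(\bfm)$.

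A marked dilation surface has two topological invariants. Its \emph{holonomy} $\rho\in H^1(\Sigma,\R)$ records the logarithm of the dilation factor along each loop. Its \emph{framing} $f$ is the homotopy class of a vector field of constant direction on $\Sigma\setminus S$. Apisa, Bainbridge and Wang \cite{ABW} proved that each marked conformal structure carries exactly one dilation structure with a given framing. So the components of $\ModD(\bfm)$ are the quotients $\Teich/\Mod[f]$, where $\Mod[f]$ is the stabilizer of $f$, and each framing gives a map
\[
\hol_f\colon \Teich\to H^1(\Sigma,\R).
\]
We write $L_f(\rho)$ for its fiber over $\rho$.

The fiber over $0$ consists of translation surfaces. By Veech \cite{veech93}, the other fibers are complex manifolds of dimension $2g-3+n$. The images of their components in $\ModD(\bfm)$ are the leaves of the \emph{isoholonomic foliation}. Since the action of $\mathrm{SL}(2,\R)$ does not change the holonomy, it is these leaves that play the role of the strata of translation surfaces. Our main theorem classifies them.

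\begin{thm}\label{T:main}
Let $f$ be any framing with the turning numbers prescribed by $\bfm$, and let $\rho\neq0$. Then $L_f(\rho)$ is nonempty. If $(g,n)\neq(2,1)$, it is connected. If $(g,n)=(2,1)$, its components are permuted transitively by the point-pushing maps that preserve $f$.
\end{thm}

No genericity is assumed of $\rho$. The statement is false for $\rho=0$: by Kontsevich and Zorich \cite{KZ}, that fiber may be empty, and it may be disconnected because of hyperelliptic components. Both phenomena disappear for every nonzero holonomy, however small.

Calderon and Salter \cite{CS} proved that for $g\geq5$ the monodromy group of a non-hyperelliptic component of a stratum of translation surfaces is $\Mod[f]$. Theorem~\ref{T:main} immediately gives the analogue for leaves.

\begin{cor}
If $(g,n)\neq(2,1)$ and $\rho\ne0$, the orbifold fundamental group of the leaf with framing $f$ and holonomy $\rho$ surjects onto the stabilizer of $\rho$ in $\Mod[f]$.
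\end{cor}

It also reduces the dynamics of the foliation to a linear action, in every stratum.

\begin{thm}\label{T:transfer}
Let $\mathcal D=\Teich/\Mod[f]$ be a component of $\ModD(\bfm)$, and let $\Gamma_f$ be the image of $\Mod[f]$ in $\Sp(2g,\Z)$, a subgroup of finite index.
\begin{itemize}
\item[(a)] The holonomy gives a bijection between the leaves in $\mathcal D$ and the orbits of $\Gamma_f$ on $H^1(\Sigma,\R)\setminus\{0\}$.
\item[(b)] A leaf is closed if its holonomy is a real multiple of an integral class. Otherwise it is dense in $\mathcal D$.
\item[(c)] The foliation of $\mathcal D$ is ergodic for the Lebesgue measure class.
\end{itemize}
\end{thm}

The proof lets the holonomy vary along the ray $t\rho$, $t>0$. In \S\ref{S:scaling} we show by linear programming duality that this does not join distinct components. In \S\ref{S:large} we show that the leaves are very flexible when $t$ is large and the conformal structure is bounded: one can move the Riemann surface at will, and correct the holonomy by sending the cone points around loops. In \S\ref{S:Hopf} we show that every component reaches this regime. What remains is an ambiguity in a surface braid group, which we remove in \S\ref{S:braids} with Bieri--Neumann--Strebel invariants.

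We do not know whether $L_f(\rho)$ is connected when $(g,n)=(2,1)$. We also do not treat poles, cone points with nontrivial local holonomy, or affine surfaces with nonreal holonomy.

We end the introduction by placing these results among earlier ones. The holonomy map was introduced by Veech \cite{veech93}, and its local structure is worked out in \cite{ABW2}. The foliation of strata of dilation surfaces is discussed by Ghazouani \cite{Gh}. Apisa and Salter \cite{AS} construct $\mathrm{SL}(2,\R)$-invariant measures on related spaces. For unitary holonomy, the leaves were studied in genus one by Ghazouani and Pirio \cite{GP}. Those with finite holonomy are components of strata of $k$-differentials, recently classified by Apisa and Aygun \cite{AA}. We know of no earlier classification of the leaves of dilation surfaces in genus $g\geq2$.

Our model is the transfer principle of Calsamiglia, Deroin and Francaviglia \cite{CDF} for the isoperiodic foliation of the Hodge bundle, extended in part to strata by Winsor \cite{Wi}. From \cite{CDF} we take the idea of arguing by induction through curves of compact type. The Hopf surfaces of \S\ref{S:Hopf} are due to Duryev, Fougeron and Ghazouani \cite{DFG}. The genericity of Morse--Smale affine foliations, which lies behind Proposition~\ref{P:Hopf}, goes back to Liousse \cite{Li}. Kernels of Abel--Jacobi homomorphisms on braid groups were used to study strata by Walker \cite{Wa}.

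\section{The holonomy equation}\label{S:equation}

In this section we write the leaves as the solutions of an equation on Teichm\"uller space, and we extend that equation to some nodal curves. Put $V=H^1(\Sigma,\R)$ and $\Lambda=H^1(\Sigma,2\pi\Z)$.

\subsection{Smooth curves}
Let $y=(X,p_1,\dots,p_n)\in\Teich$ and $D=\sum m_ip_i$. Up to scale, there is a unique multivalued holomorphic one-form $\omega_0$ on $X$ with divisor $D$ and multipliers of modulus one. Write its multipliers as $e^{-iB(y)}$, with $B(y)\in V/\Lambda$. Up to sign, $B(y)$ is the point $\mathcal O(D)\otimes K_X^{-1}$ of the Jacobian, regarded as a real torus.

Given $\rho\in V$, let $\alpha$ be the holomorphic form with $[\Re\alpha]=\rho$, and put $J_y\rho=[\Im\alpha]$. The \emph{Hodge norm} $\|\rho\|_y$ is the $L^2$ norm of $\alpha$. Each complex affine structure on $X$ with orders $\bfm$ is given by $e^{\int\alpha}\omega_0$ for a unique $\alpha$ \cite[Theorem 2.1]{ABW}, and this form has multipliers $\exp(\rho+i(J_y\rho-B(y)))$. So $y$ carries a dilation structure with holonomy $\rho$ exactly when
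\begin{equation}\label{E:basic}
J_y\rho=B(y)\quad\text{in }V/\Lambda .
\end{equation}
By \cite[Theorem 1.3]{ABW}, the framings $f$ correspond to the lifts $B_f\colon\Teich\to V$ of $B$, and $L_f(\rho)=\{y: J_y\rho=B_f(y)\}$.

Let $\cI\subset\Mod$ be the group acting trivially on $V$. It contains the pure braid group $\Br$ of $n$ points on $\Sigma$. The formula
\[
h(\phi)=B_f(\phi y)-B_f(y)
\]
defines a homomorphism $h\colon\cI\to\Lambda$, whose kernel is $\cI\cap\Mod[f]$. By Abel's theorem, pushing $p_i$ around a loop contributes $2\pi m_i$ times the dual class of the loop, up to a universal sign. In particular $h(\Br)=r\Lambda$, where $r=\gcd(m_i)$.

The definitions of $B$ and $J$ make sense in any genus $g\geq1$ and for any integer orders.

\begin{lem}\label{L:subm}
In this generality the following hold.
\begin{enumerate}
\item If $\rho\neq0$, then $y\mapsto J_y\rho$ is a submersion. In genus one it is a diffeomorphism from the upper half-plane onto an open half-plane of $V$ bounded by the line $\R\rho$.
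\item If $\rho\neq0$ or some order is negative, then $y\mapsto J_y\rho-B(y)$ is a submersion at each solution of \eqref{E:basic}.
\end{enumerate}
\end{lem}

\begin{proof}
By Rauch's formula, the coderivative in (1) is a constant times multiplication by $\alpha$, from one-forms to quadratic differentials. This is injective. In genus one, $\rho+iv$ is holomorphic for some complex structure exactly when $\rho\wedge v>0$, and that structure is unique.

The holonomy map on complex affine surfaces is a submersion except at finite-area translation surfaces; see \cite{veech93} and, when there are poles, \cite[Theorem 1.5]{ABW2}. In the coordinates $(y,\rho)$ its logarithm is $\rho+i(J_y\rho-B(y))$, which gives (2).
\end{proof}

From now on we fix $\rho\neq0$, write $u(y)=J_y\rho$, and study the pairs $(y,t)$ with $t>0$ and
\begin{equation}\label{E:main}
t\,u(y)=B(y).
\end{equation}
We call these \emph{solutions}. They are the dilation surfaces with holonomy $t\rho$.

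\subsection{Curves of compact type}
Let $\cY=\Teich/\cI$ be Torelli space. Let $\overline\cY$ be the space of stable $n$-pointed curves of compact type with a marking of their first homology. It is a complex manifold in which $\cY$ is the complement of a normal crossing divisor.

The Jacobians, and with them $u$, extend over $\overline\cY$. So does $B$; see \cite{Hain,GZ}. On a nodal curve, assign integer orders to the two branches of each node so that they add up to $-2$, and so that the orders on a component of genus $k$ add up to $2k-2$. Then $B$ is computed component by component. So a nodal curve solves \eqref{E:main} if and only if each of its components does.

We will only use the open subset $\cY'\subset\overline\cY$ formed by the curves of two types.
\begin{itemize}
\item[(I)] The class $\rho$ is nonzero on each component of positive genus. This includes all smooth curves.
\item[(II)] There are two components $E$ and $Y$. The component $E$ has genus one, $\rho$ vanishes on it, and it carries exactly one marked point, of order at least $2$.
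\end{itemize}
Let $\cL'\subset\cY'\times\R_{>0}$ be the set of solutions.

\begin{lem}\label{L:boundary}
\leavevmode
\begin{enumerate}
\item $\cL'$ is a manifold, and each of its components meets $\cY\times\R_{>0}$ in a nonempty connected set.
\item At a curve of type \textup{(I)}, the restriction of $u$ to the boundary stratum through that curve is a submersion.
\item At a curve of type \textup{(II)}, $u$ is a submersion if the form $\alpha$ on $Y$ does not vanish at the node.
\end{enumerate}
\end{lem}

\begin{proof}
In type (II) the node has negative order on $E$. So by Lemma~\ref{L:subm}(2), the restriction of $tu-B$ to each boundary stratum of $\cY'$ is a submersion at every solution. Hence $\cL'$ is a manifold transverse to the boundary, which therefore has real codimension two in it. This proves (1), and (2) is Lemma~\ref{L:subm}(1).

For (3), variations of $Y$ give the directions in $H^1(Y,\R)$. Open the node $q\in Y$ with a plumbing parameter $\epsilon$. To first order, the off-diagonal block of the period matrix is a nonzero constant times $\epsilon$ times the vector of values at $q$ of the normalized forms of $Y$ \cite[Chapter III]{Fay}. So the periods of $\alpha$ on $E$ are $a$ and $a\tau+c\,\epsilon\,\alpha(q)+o(\epsilon)$, where $c\neq0$ and $\tau$ is the modulus of $E$. Their real parts vanish, which determines $a$. Their imaginary parts are then, to first order, an invertible real linear function of $\epsilon$.
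\end{proof}

\section{Scaling the holonomy}\label{S:scaling}

We now show that varying $t$ does not join different components. Let
\[
\cL_f=\{(y,t)\in\Teich\times\R_{>0}: y\in L_f(t\rho)\}.
\]

\begin{prop}\label{P:ray}
There is a locally constant map from $\cL_f$ to $\pi_0(L_f(\rho))$ that sends $(y,1)$ to the component of $y$.
\end{prop}

\begin{proof}
The circle of directions is connected, so we may equip each surface with a horizontal direction. A \emph{rectangulation} is a finite cell decomposition, with $S$ among its vertices, whose faces are rectangles with horizontal and vertical sides. A side may consist of several edges.

Let $R$ be a rectangulation of a surface in $L_f(t\rho)$. Choose a cocycle $c$ on the dual graph that represents $\rho$. Let $Q_e^-$ and $Q_e^+$ be the rectangles below and above a horizontal edge $e$. We can give each rectangle a chart so that, if $e$ has length $x_e$ in $Q_e^-$, it has length $e^{tc(e)}x_e$ in $Q_e^+$, and likewise for vertical edges. Each rectangle $Q$ gives an equation
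\begin{equation}\label{E:flow}
\sum_{e:\,Q_e^-=Q}x_e=\sum_{e:\,Q_e^+=Q}e^{tc(e)}x_e .
\end{equation}
The vertical edges satisfy a second, independent system of the same form. Conversely, positive solutions of the two systems define a dilation surface. It has the same cone angles and framing, and its holonomy is $t\rho$. These solutions form a convex set $W(R,t)$, which maps continuously to $L_f(t\rho)$.

We claim that $W(R,t)$ is nonempty for all $t>0$ as soon as it is nonempty for one. By Stiemke's lemma, \eqref{E:flow} fails to have a positive solution if and only if there is a real function $\varphi$ on the set of rectangles such that
\[
\varphi(Q_e^-)\geq e^{tc(e)}\varphi(Q_e^+)\quad\text{for all }e,
\]
with at least one inequality strict. If $\varphi$ has this property for $t$, then $\sgn(\varphi)|\varphi|^{s}$ has it for $st$, for any $s>0$. The same applies to the vertical system, and the claim follows.

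Send the surface to the component of $L_f(\rho)$ containing the image of $W(R,1)$. This does not depend on $R$. Indeed, two rectangulations $R_1,R_2$ of one surface have a common refinement $R$. A surface given by $W(R,1)$ is also rectangulated by $R_1$ and by $R_2$, so it lies in the images of both $W(R_1,1)$ and $W(R_2,1)$.

To see that the map is locally constant, take $R$ to be cut out by finitely many short horizontal and vertical segments in general position. These include an initial piece of each horizontal and vertical ray from $S$, and every endpoint outside $S$ lies in the interior of a perpendicular segment. Outside $S$ all intersections are then transverse. So every nearby surface, with any nearby holonomy, has a rectangulation isotopic to $R$ with the same combinatorics.
\end{proof}

\section{Surfaces with large holonomy}\label{S:large}

In this section we study \eqref{E:main} when $t$ is large and $y$ is bounded. The equation then says that $u(y)$ is close to a point of the fine lattice $\Lambda/t$. Moving a cone point around a loop carries the solution to a neighboring lattice point.

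We let $\cZ$ be one of two manifolds: the open subset of $\cY'$ on which $u$ is a submersion, or $\Teich/\Br$. In the first case a \emph{component} means a component of $\cL'$. In the second it means a component of the set of solutions in $\cZ\times\R_{>0}$.

\subsection{Following a level set}
Let $y\in\cZ$ and $v_0=u(y)$. Let $Q$ be a compact connected subset of the level set $u^{-1}(v_0)$ that contains a neighborhood of $y$ in it. Lifting radial segments to a distribution transverse to the level sets, we obtain a closed ball $U\subset V$ about $v_0$ and a smooth map
\[
F\colon U\times Q\to\cZ,\qquad u(F(v,q))=v,\quad F(v_0,q)=q .
\]
Its image contains a neighborhood of $y$. Let $U_1$ and $U_2$ be the concentric balls of one half and one quarter the radius. Fix a lift $b\colon U\to V$ of $v\mapsto B(F(v,y))$, and fix finitely many paths in $Q$ that start at $y$.

\begin{lem}\label{L:follow}
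The following hold for all large $t$ and $t'$.
\begin{enumerate}
\item For $\lambda\in\Lambda\cap tU_1$, there is a unique $v\in U$ with $tv=b(v)+\lambda$. It is continuous in $t$, and $v=\lambda/t+O(1/t)$. We write $[\lambda,t]$ for the solution $(F(v,y),t)$.
\item Along each chosen path $q_s$, this solution continues to solutions $(F(v_s,q_s),t)$ with $v_s=v+O(1/t)$. If the path is a loop along which $B$ has monodromy $\kappa\in\Lambda$, the continuation ends at $[\lambda+\kappa,t]$.
\item Every solution $(y',t)$ with $y'$ close to $y$ is joined, by a path of solutions near $y$, to some $[\lambda,t]$ with $\lambda/t=u(y')+O(1/t)$.
\item Let $H$ be the group generated by the monodromies of the chosen loops. Suppose that $\lambda\in tU_2$, $\lambda'\in t'U_2$ and $\lambda'-\lambda\in H$. Suppose also that $t=t'$ or that $H$ has finite index in $\Lambda$. Then $[\lambda,t]$ is joined to $[\lambda',t']$ by varying $t$ and following the chosen loops and their inverses.
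\end{enumerate}
\end{lem}

\begin{proof}
Along a path $q_s$, continue $b$ to a lift $b_s$ of $B(F(\cdot,q_s))$. These lifts are bounded in $C^1$. So for large $t$ the map $v\mapsto(b_s(v)+\lambda)/t$ is a contraction of $U$, which proves (1) and (2). For (3), write $y'=F(v,q)$ and apply the same argument to a short path from $q$ to $y$.

For (4), the segment from $(\lambda,t)$ to $(\lambda',t')$ lies in the convex cone where $\lambda/t\in U_2$. Under either hypothesis it stays within a bounded distance of a path in $(\lambda+H)\times\R$ made of the permitted moves. For large $t$ and $t'$, that path remains in the cone where $\lambda/t\in U_1$.
\end{proof}

\subsection{Large components}
\begin{definition}
Given a component $\cC$, let $\Omega(\cC)$ be the set of $y\in\cZ$ such that $\cC$ contains a sequence $(y_k,t_k)$ with $y_k\to y$ and $t_k\to\infty$. We call $\cC$ \emph{large} if $\Omega(\cC)\neq\emptyset$.
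\end{definition}

\begin{prop}\label{P:large}
\leavevmode
\begin{enumerate}
\item If $\cC$ is large, then $\Omega(\cC)$ contains every smooth curve in $\cZ$.
\item For each compact $K\subset\mathcal M_{g,n}$ there is a constant $R$, independent of $\rho$, with the following property. Any component containing a solution $(y,t)$ with $y$ over $K$ and $\|t\rho\|_y\geq R$ is large.
\end{enumerate}
\end{prop}

\begin{proof}
The set $\Omega=\Omega(\cC)$ is closed. By parts (2) and (3) of Lemma~\ref{L:follow}, it is a union of components of level sets of $u$. Suppose that $y\in\Omega$ and that loops in its level set have monodromies generating $H$. By part (4) with $t=t'$, $\Omega$ contains $F(v,y)$ for every $v\in v_0+\R H$ close to $v_0$.

If $y$ is smooth, the loops that move the marked points on a fixed curve give $H=r\Lambda$. So $\Omega$ is open and closed in the connected set of smooth curves, and it suffices to find one smooth curve in $\Omega$.

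If $y\in\Omega$ has type (I), its level set is transverse to the boundary by Lemma~\ref{L:boundary}(2). So the component of $y$ in that level set contains smooth curves. If $y$ has type (II), move the marked point of $E$ around loops in $E$ that avoid the node. These lie in the level set, and their monodromies span $H^1(E,\R)$. Hence $\Omega$ contains points near $y$ at which the $H^1(E,\R)$-component of $u$ is nonzero. That component vanishes on the boundary divisor through $y$, so these points are smooth. This proves (1).

For (2), let $y$ be smooth and take $H=r\Lambda$. By parts (3) and (4) of Lemma~\ref{L:follow}, any solution near $y$ with $t$ above some threshold is joined to solutions $[\lambda',t']$ with $t'\to\infty$ and $\lambda'/t'\to v_0$. The map $F$ can be chosen to depend smoothly on $\rho$, so the threshold and the neighborhood are locally uniform in $(y,\rho)$. After changing the marking and rescaling $\rho$, we may assume that $y$ lies in a fixed compact set and $\|\rho\|_y=1$. Now (2) follows by compactness.
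\end{proof}

\section{Hopf surfaces and their degenerations}\label{S:Hopf}

The goal of this section is the following theorem.

\begin{thm}\label{T:alllarge}
Every component of $\cL'$ is large.
\end{thm}

We first find in each component a surface described by a ribbon graph. If the graph has a part that can be collapsed, we pass to a curve of compact type and use induction. Otherwise we reach the regime of Proposition~\ref{P:large}(2) by an explicit construction.

\subsection{Finding a Hopf surface}
A closed geodesic $\gamma$ avoiding $S$ is \emph{hyperbolic} if $\rho(\gamma)\neq0$. It then lies in a \emph{hyperbolic cylinder}, the quotient of a sector of the universal cover of $\C^*$ by a dilation. Otherwise it lies in a flat cylinder. We use three known facts.
\begin{itemize}
\item[(C1)] Every closed dilation surface has a closed geodesic avoiding its cone points \cite[Theorem 1.1]{BGT}.
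\item[(C2)] On a connected dilation surface with nonempty geodesic boundary, consider a continuous family of rays from one point, which may be singular, indexed by an open interval of directions. Then on some open subinterval, either all the rays accumulate on hyperbolic closed geodesics, or all of them reach the boundary (\cite[Corollary 4.6]{Ta}; see also \cite[\S2]{BGT}).
\item[(C3)] In genus at least two, the boundary of a maximal cylinder is a union of saddle connections \cite{DFG}.
\end{itemize}
We also use a standard consequence of the Poincar\'e--Hopf theorem. Suppose that every separatrix of a directional foliation, incoming or outgoing, meets a given finite union of disjoint closed transversals. Cut along the transversals, and along each separatrix up to its first meeting with them. Then each piece is a rectangle crossed by the leaves, or an annulus without singularities bounded by transversals.

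\begin{lem}\label{L:hyp}
Any surface in $L_f(\rho)$ can be deformed within $L_f(\rho)$ to one with a hyperbolic closed geodesic.
\end{lem}

\begin{proof}
Suppose it has none. By (C1) it has a flat cylinder, with core $\gamma$. Cut along $\gamma$ and apply (C2) to each separatrix in turn. This gives a direction transverse to $\gamma$ in which every separatrix, incoming or outgoing, meets $\gamma$. As $g\geq2$, all the resulting pieces are rectangles.

Each rectangle gives a loop, made of one of its leaves and an arc of $\gamma$. Together with $\gamma$, these loops generate $H_1(\Sigma\setminus S)$. Since $\rho(\gamma)=0$ and $\rho\neq0$, one of them has nonzero holonomy. Twisting the surface along $\gamma$ does not change $\rho$, and a suitable twist closes up the corresponding leaf.
\end{proof}

Following \cite{DFG}, we call a dilation surface a \emph{Hopf surface} if every vertical separatrix is a saddle connection and the complement of their union $G$ is a union of hyperbolic cylinders. The angles of these cylinders are positive multiples of $\pi$. We regard $G$ as a ribbon graph with vertex set $S$. It may be disconnected. Its boundary components, which we call \emph{faces}, are paired by the cylinders.

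\begin{prop}\label{P:Hopf}
Every component of $\cL'$ contains a Hopf surface. It also contains the Hopf surfaces obtained from this one by changing $t$ and the lengths of the edges to arbitrary positive numbers.
\end{prop}

\begin{proof}
By Lemma~\ref{L:hyp} we may start from a surface with a hyperbolic closed geodesic $\gamma$. Let $I$ be a small interval of directions of closed geodesics in its cylinder, near the direction of $\gamma$ but not containing it. A line with direction in $\pm I$ that crosses $\gamma$ stays in the cylinder in the future or in the past, and there it converges to a closed geodesic. For a ray from a cone point, this must happen in the future. So applying (C2) to each separatrix in turn, on the surface cut along $\gamma$, we find a direction in which every separatrix converges to a hyperbolic closed leaf. Call this direction horizontal.

Surround these closed leaves by thin annuli with transverse boundary, and cut as above. Each rectangle outside the annuli extends to a bi-infinite horizontal strip. The strip has one cone point on each side, since there are no horizontal saddle connections. Join the two by a saddle connection crossing the strip, oriented upwards, and let $G$ be the union of these edges. The half-strips spiral onto the closed leaves. By (C3), an annulus without singularities between two closed leaves is a hyperbolic cylinder.

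It follows that each component of the complement of $G$ is an annulus whose core $\gamma$ has $\rho(\gamma)\neq0$, and that it has the following form. The horizontal rays divide the universal cover of $\C^*$ into open half-planes. The annulus is the quotient, by the dilation $e^{t\rho(\gamma)}$, of the region between two invariant polygonal lines lying in two different half-planes.

Fix a cocycle representing $\rho$ and a chart along each edge $e$, so that $e$ has a vector $z_e$ with $\Im z_e>0$. Now let the $z_e$ be any vectors in the upper half-plane and let $t>0$ be arbitrary. Lay out the edges of each face in order, rescaling them as $t\rho$ prescribes. The result is a rising polygonal line invariant under a dilation of ratio $e^{t\rho(\gamma)}\neq1$. So it lies on one side of the horizontal line through the center of that dilation, and on the same side as before. Put the two lines belonging to an annulus in the same half-planes as before, with their centers at the origin and with the relative scale prescribed by $t\rho$. Gluing the resulting annuli gives a surface with holonomy $t\rho$, which depends continuously on $t$ and the $z_e$. When all $z_e$ are vertical it is a Hopf surface.
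\end{proof}

\subsection{Collapsing edges}
Two loops of $G$ at the same vertex are \emph{interlaced} if their ends alternate around that vertex.

\begin{lem}\label{L:collapse}
Let $G'\subset G$ be an edge with distinct endpoints or a pair of interlaced loops. Then the component of $\cL'$ containing the Hopf surface contains a curve with two components $Y'$ and $Y$. Here $Y'$ has genus zero in the first case and one in the second, its marked points are the vertices of $G'$, its homology is that of $G'$, and $\rho$ is nonzero on $Y$.
\end{lem}

\begin{proof}
The ribbon graph $G'$ has a single boundary component, and it runs along both sides of each edge. A face of $G$ lies to the left of all its edges or to the right of all of them. So every face of $G$ has an edge outside $G'$.

Multiply the lengths of the edges of $G'$ by $\epsilon\to0$. No cylinder degenerates. So away from $G'$ the surfaces converge to a Hopf surface $Y$ with graph $G/G'$. This surface has hyperbolic cylinders, so $\rho\neq0$ on it. Near $G'$, after rescaling by $1/\epsilon$, the surfaces converge to $G'$ with finitely many half-planes attached. That is a surface $Y'$ of the genus of $G'$ with one end, which is conformally a puncture.

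Large compact pieces of the two limits embed disjointly in our surfaces, with dilatation tending to one, and their complement is an annulus. Hence the surfaces converge in $\overline\cY$ to the nodal curve $Y'\cup Y$. A vertex with interlaced loops has order at least two, since a vertex of order one has two incoming and two outgoing half-edges in alternating order. So the limit lies in $\cY'$, and it is a solution by continuity.
\end{proof}

\subsection{Planar graphs}
\begin{prop}\label{P:planar}
Suppose that every edge of $G$ is a loop and that no two are interlaced. Then the component of $\cL'$ containing the Hopf surface is large.
\end{prop}

\begin{proof}
Each component of $G$ is planar. It has one vertex $p$, of some order $m\geq1$, and $m+2\geq3$ faces. We index the faces by $j$, and write $j'$ for the face at the other end of the same cylinder.

\emph{Step 1: a family of plumbed surfaces.} Attach a hyperbolic cylinder of infinite angle to each face. Each component of $G$ becomes a sphere, which we call a \emph{core}, with $p=\infty$ and with affine structure
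\[
\omega=\prod_j(z-a_j)^{-1+it\lambda_j}\,dz .
\]
The product is over the faces of that component. The numbers $\lambda_j$ are real and nonzero, they sum to zero on each core, and $\lambda_{j'}=-\lambda_j$. The number $2\pi|\lambda_j|$ is the absolute value of $\rho$ on the core curve of the cylinder.

Now let the configuration $a=(a_j)$ of distinct points on each core be arbitrary. Let $r_j=\prod_{k\neq j}(a_j-a_k)^{-1}$ be the residues of $\omega$ at $t=0$, and put
\[
C_j=r_j\prod_{k\neq j}(a_j-a_k)^{it\lambda_k},\qquad s=it\lambda_j .
\]
Near $a_j$, take the coordinate $\zeta=(z-a_j)+\cdots$ in which the form $\sum_k\lambda_k\,dz/(z-a_k)$ equals $\lambda_j\,d\zeta/\zeta$. Then
\[
\omega=C_j\,\zeta^{s}\Big(1+\sum_{l\geq1}h_l\zeta^l\Big)\frac{d\zeta}{\zeta},
\]
with $h_l$ independent of $t$. Define
\[
\varphi=\sum_{l\geq1}\frac{h_l\zeta^l}{s+l},\qquad \xi_j=\zeta\,(1+s\varphi)^{1/s}.
\]
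Then $\omega=C_j\,\xi_j^{\,s}\,d\xi_j/\xi_j$. Since $s$ is imaginary, both $|\varphi|$ and $|s\varphi|$ are at most $\sum|h_l||\zeta|^l$. So the $\xi_j$ form a precompact family of coordinates on a fixed disk, for all $t>0$ and for $a$ in any compact set.

For each cylinder, label its ends so that $\lambda_j>0$, and plumb by $\xi_j\xi_{j'}=q_j$. We require the two forms to agree up to the factor $e^{tc_j}$, where $c_j$ is the real constant prescribed by $\rho$. That is,
\[
it\lambda_j\log q_j=\log(-C_{j'}/C_j)+tc_j .
\]
All branches are continued along the path followed by $(a,t)$, so the holonomy remains $t\rho$. Taking imaginary parts gives
\begin{equation}\label{E:q}
\log|q_j|=-\frac{\Theta_j}{t\lambda_j}+G_j(a),\qquad \Theta_j=\arg(-r_j/r_{j'}).
\end{equation}
Here $\Theta_j$ is a continuous branch of the argument, and $G_j$ is a linear combination of the functions $\log|a_k-a_l|$. The plumbing is defined when the $|q_j|$ are small. So for each compact set of configurations there is an $M$ such that \emph{the plumbed surface is defined whenever $\Theta_j\geq Mt$ for all $j$}.

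\emph{Step 2: the starting point.} Fix the edge lengths of the Hopf surface and let $t\to0$. In logarithmic coordinates, the infinite cylinders of a core converge to half-infinite flat cylinders, and the gluing maps along the edges converge to isometries. So the configurations converge to a configuration $a^0$, whose residues are real: up to sign and a factor $2\pi$, they are the perimeters of the faces. For generic edge lengths they are \emph{nonresonant}, meaning that no nonempty proper subset of the residues of a core has sum zero.

The closed geodesics near $a_j$ are the circles $|\xi_j|=\text{const}$, and their direction turns by $t\lambda_j\,d\log|\xi_j|$. So a cylinder of angle $k_j\pi$ has $\log|q_j|=-k_j\pi/(t\lambda_j)+O(1)$. By \eqref{E:q}, $\Theta_j\to k_j\pi\geq\pi$. Consequently, given any path of configurations from $a^0$ along which all $\Theta_j$ stay positive, we can follow it inside our component once $t$ is small enough.

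\emph{Step 3: widening the cylinders.} For genus zero differentials with a single zero, the residue map is a finite covering over the nonresonant residues \cite{GT}. So every path of nonresonant residues lifts to a path of configurations. Resonance has real codimension two and can be avoided by a small perturbation. We claim that any one $\Theta_j$ can be increased by $2\pi$ along a closed path of residues, so that the other angles return to their values and all angles stay positive.

Call a face \emph{free} if another residue of its core has the same sign. Suppose a cylinder has a free face. Make the residue of that face very small, compensating with the other residue of the same sign. Turn it once around zero in the appropriate sense, and then restore its size. This proves the claim for that cylinder. The reverse loop lowers its angle again.

Suppose instead that neither face of the cylinder is free, and consider the core of one of them. It has at least three faces, and all the others have the opposite sign. So they are free, and they belong to other cylinders. Widen those cylinders first. Then multiply all the residues of this core by $e^{i\theta}$, with $\theta$ making one full turn in the sense that increases $\Theta_j$. Finally restore the other angles. This proves the claim.

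\emph{Step 4: increasing $t$.} For every large $N$, Step 3 leads to a configuration with all $\Theta_j\in[N,N+2\pi]$ and with the same residues as $a^0$. Up to translation there are only finitely many such configurations. Let $M$ be the constant of Step 1 for them. Keep the configuration fixed and increase $t$ to $N/M$. By \eqref{E:q}, the numbers $\log|q_j|$ are then bounded independently of $N$. So the resulting surfaces lie over a fixed compact subset of $\mathcal M_{g,n}$. The core curves $\gamma$ of the cylinders have bounded length on them, while $t|\rho(\gamma)|\to\infty$. Hence the Hodge norm of $t\rho$ tends to infinity, and Proposition~\ref{P:large}(2) applies.
\end{proof}

\subsection{The induction}
We need one observation about a component $E$ of genus one and modulus $\tau$, with two special points $p,q$ of orders $k,-k$, where $k>0$. Identifying $E$ with a real torus, equation \eqref{E:main} on $E$ reads
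\begin{equation}\label{E:torus}
k(p-q)=\pm\,t\,u(\tau).
\end{equation}
So every path in the variables $(\tau,t)$ lifts to a path of solutions, provided we allow $p$ to meet $q$. When it does, a rational component carrying $p$ appears at the node. If $\rho$ vanishes on $E$, then $p-q$ is constant and this does not occur.

\begin{proof}[Proof of Theorem~\ref{T:alllarge}]
We induct on $(g,n)$ in lexicographic order. Let $\cC$ be a component, and let $G$ be the graph of a Hopf surface in it. By Proposition~\ref{P:planar}, we may assume that $G$ has an edge with distinct endpoints or a pair of interlaced loops.

\emph{Case 1: an edge has distinct endpoints.} Collapse it by Lemma~\ref{L:collapse}. The component $Y$ has genus $g$ and $n-1$ cone points. By induction and Proposition~\ref{P:large}(1), $Y$ can be deformed through solutions to a sequence that has $t\to\infty$ and converges to a smooth curve. Reattach the three-pointed sphere. This gives a point of $\Omega(\cC)$ of type (I).

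\emph{Case 2: two loops are interlaced and $g\geq3$.} Collapse them, at a vertex of order $k\geq2$. We obtain a curve $E\cup Y$, where $Y$ has genus $g-1\geq2$ and nonzero holonomy. The node has order $k-2$ on $Y$. If $k=2$, it is a free point that does not enter the equation, and we carry it along any path avoiding the other marked points.

By induction and Proposition~\ref{P:large}(1), $Y$ can be deformed through solutions to a sequence with $t\to\infty$ that converges to any smooth pointed curve we choose. We choose one on which $\alpha$ does not vanish at the node. On $E$, keep $\tau$ fixed and solve \eqref{E:torus}. A subsequence converges to a curve of type (I) or (II), at which $u$ is a submersion by Lemma~\ref{L:boundary}. So $\cC$ is large.

\emph{Case 3: two loops are interlaced and $g=2$.} Then $\bfm=(2)$ and $G$ has three loops. Incoming and outgoing half-edges alternate around the vertex, so each loop is interlaced with an even number of the others. Hence all three are pairwise interlaced. A face has nonzero holonomy, so some loop does too. Collapse it together with another loop. We obtain two curves $E$ and $Y$ of genus one, with $\rho$ nonzero on both and the cone point $p$ on $E$.

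On $Y$ the equation says that $t\,u(\tau_Y)$ is a fixed lattice vector. By Lemma~\ref{L:subm}(1) this remains solvable as $t$ varies, so we can make $t$ as large as we wish. Fix $\tau_0$ in the upper half-plane. Since $u$ is an open map, \eqref{E:torus} shows that for large $t$ we can move $\tau_E$ to a point near $\tau_0$ at which $p$ meets the node. Now $p$ lies on a sphere between $E$ and $Y$. Let $p$ continue onto $Y$, keeping $\tau_E$ fixed, and use \eqref{E:torus} on $Y$ to move $\tau_Y$ to $\tau_0$. All these curves have type (I). As $t\to\infty$, a subsequence converges to a curve of type (I), so $\cC$ is large.
\end{proof}

\section{Braids and the topology of leaves}\label{S:braids}

Theorem~\ref{T:alllarge} will let us bring any two points of $\cL_f$ to the same Riemann surface, with markings that differ by an element of $\ker h$. Lemma~\ref{L:follow} can follow only finitely many loops at a time, so we need a finite generation statement.

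\subsection{Finitely generated kernels}
Let $\chi$ be a nonzero homomorphism from a finitely generated group $\Gamma$ to $\R$. Call $\Gamma$ \emph{$\chi$-connected} if the part of its Cayley graph where $\chi\geq0$ is connected. Call an element \emph{live} if $\chi$ is nonzero on it. We use the following facts from \cite{BNS}; see also \cite{St}.
\begin{itemize}
\item[(B1)] Let $h\colon\Gamma\to\Lambda$ have image of finite index. If $\Gamma$ is $(\ell\circ h)$-connected for every nonzero linear form $\ell$ on $V$, then $\ker h$ is finitely generated.
\item[(B2)] A group with a live central element is $\chi$-connected.
\item[(B3)] A group generated by two $\chi$-connected subgroups with a live element in common is $\chi$-connected.
\end{itemize}
By (B2) and (B3), a $\chi$-connected subgroup stays $\chi$-connected if we adjoin an element that commutes with one of its live elements. We call this an \emph{elementary enlargement}.

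\begin{lem}\label{L:braid}
Let $\Sigma'$ be a closed surface of genus at least two, with at least two marked points carrying nonzero weights $k_i$. Let $\ell$ be a nonzero linear form on $H_1(\Sigma',\R)$. For a pure braid with strands $\beta_i$, put $\chi=\sum k_i\ell(\beta_i)$. Then the pure braid group is $\chi$-connected. The same holds for its central extension obtained by replacing one marked point by a boundary component.
\end{lem}

\begin{proof}
Suppose that a $\chi$-connected subgroup contains the push of $p_j$ along a simple loop $\delta$ with $\ell(\delta)\neq0$. We show that elementary enlargements adjoin all pushes of $p_j$.

Extend $a_1=\delta$ to a standard system of loops $a_1,b_1,a_2,b_2,\dots$ based at $p_j$. Replacing the class of $a_2$ by $a_2+a_1$ if necessary, we can arrange that $\ell(a_2)\neq0$. Add loops $\delta_1,\delta_2,\dots$ parallel to $a_1$, cutting off the other marked points one at a time. All these loops meet only at $p_j$, and they generate the fundamental group of the complement of the other marked points.

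Let $c$ be one of $a_i,b_i$ with $i\geq2$. Then $a_1\cup c$ has connected complement, and this complement contains a curve parallel to $a_1$. Choose such a curve through another marked point. The push of that point along it is live, and it commutes with the pushes of $p_j$ along $a_1$ and along $c$. So two elementary enlargements adjoin $c$. In particular we obtain the live element $a_2$. The same argument, with $a_2$ in place of $a_1$, adjoins $b_1$ and the $\delta_i$.

Start with the cyclic group generated by one live push. A parallel curve through any other marked point gives a live push of that point which commutes with it. So we obtain all pushes of all the points, and these generate the braid group. In the central extension, pushes with disjoint supports still commute, and the boundary twist is one more elementary enlargement.
\end{proof}

A loop in $\cY$ defines an element of $\cI$, once a lift of its base point to $\Teich$ is chosen.

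\begin{prop}\label{P:group}
Suppose $(g,n)\neq(2,1)$. There are a point $y_*\in\Teich$ and a finitely generated group $\Gamma$, with $\Br\subset\Gamma\subset\cI$, such that $\ker h\cap\Gamma$ is finitely generated and every element of $\Gamma$ is represented by a loop at $y_*$ in a level set of $u$ in $\cY$.
\end{prop}

\begin{proof}
If $n\geq2$, take $\Gamma=\Br$ and apply Lemma~\ref{L:braid} and (B1).

Let $n=1$ and $g\geq3$, so that the cone point $p$ has order $m=2g-2\geq4$. Write $\Sigma=T_1\cup T_2\cup\Sigma_0$, where $T_1$ and $T_2$ are disjoint one-holed tori and $p\in\Sigma_0$. We can choose the pieces so that $\rho$ is nonzero on each of them. Let $G_j$ be the group generated by the twist about $\partial T_j$ and by the maps that push $p$ and the handle $T_j$ around $\Sigma\setminus T_j$. It is a central extension of a braid group on two strands in genus $g-1\geq2$. Put $\Gamma=\langle G_1,G_2\rangle$. This group contains $\Br=\pi_1(\Sigma,p)$.

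Pinching $\partial T_1$ and $\partial T_2$ gives a curve of type (I). By Lemma~\ref{L:boundary}(2), its level set is transverse to the boundary. Let $y_*$ be a nearby smooth point of this level set. The level set also contains nearby curves with only $\partial T_j$ pinched. On such a curve we can move $p$ and the node around the component of genus $g-1$ without changing $u$. By transversality these loops can be pushed off the boundary within the level set. Together with a small loop around the boundary, they represent generators of $G_j$. The node has order $-2$ on that component, so $h$ is given on $G_j$ by the weights $m$ and $-2$.

It remains to check the hypothesis of (B1). Let $\chi=\ell\circ h$, and regard $\ell\neq0$ as a form on $H_1(\Sigma,\R)$ by duality. By Lemma~\ref{L:braid}, $G_j$ is $\chi$-connected if $\ell$ is nonzero on $\Sigma\setminus T_j$. If $\ell$ vanishes on both tori, then $G_1$ and $G_2$ are $\chi$-connected and share a live push of $p$ in $\Sigma_0$. So (B3) applies.

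Otherwise we may assume that $\ell$ is nonzero on $T_1$, so that $G_2$ is $\chi$-connected. Enlarge $T_j$ along an arc in $\Sigma_0$ to a one-holed torus $T_j^+$ containing $p$. Let $A_j$ be the group of pushes of $p$ inside $T_j^+$. Let $D_j\subset G_j$ be the group generated by the twist about $\partial T_j^+$ and the maps that push $T_j^+$ around its complement. Then $A_j$ commutes with $D_j$, and $h$ is given on $D_j$ by the weight $m-2\neq0$. The group $G_1$ is generated by $D_1$, $A_2$ and the pushes of $p$ in $\Sigma_0$. Hence $\Gamma=\langle G_2,D_1,A_2\rangle$. Now $D_1$ commutes with a live element of $A_1\subset G_2$, and $A_2$ commutes with a live element of $D_2\subset G_2$. So $\Gamma$ is obtained from $G_2$ by elementary enlargements.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $y_*$ and $\Gamma$ from Proposition~\ref{P:group}. If $(g,n)=(2,1)$, take any $y_*$ and $\Gamma=\Br$. Apply Lemma~\ref{L:follow} at the image of $y_*$ in $\cY$. We use loops representing generators of $\Gamma$ and, if $(g,n)\neq(2,1)$, generators of $\ker h\cap\Gamma$.

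Lift $v\mapsto F(v,y_*)$ to a map $\widetilde F\colon U\to\Teich$ through $y_*$, and take $b=B_f\circ\widetilde F$. For $\beta\in\Gamma$ with $h(\beta)\in tU_1$ and $t$ large, put
\[
\langle\beta,t\rangle=(\beta\widetilde F(v),t)\in\cL_f,\qquad\text{where}\quad tv=b(v)+h(\beta).
\]
This point lies over $[h(\beta),t]$. Following the loop that represents $\sigma\in\Gamma$ leads from $\langle\beta,t\rangle$ to $\langle\beta\sigma,t\rangle$. Since $h(\Gamma)$ has finite index, such points exist. So $\cL_f$ is nonempty, and by Proposition~\ref{P:ray} so is $L_f(\rho)$.

Consider any component of $\cL_f$. By Theorem~\ref{T:alllarge}, Lemma~\ref{L:boundary}(1) and Proposition~\ref{P:large}(1), it contains points that lie over a fixed compact subset of $\mathcal M_{g,n}$ and have $\|t\rho\|_y$ arbitrarily large. By Proposition~\ref{P:large}(2), its image in $\Teich/\Br$ is a large component. By Proposition~\ref{P:large}(1), that image accumulates at $y_*$ as $t\to\infty$. So by Lemma~\ref{L:follow}(3), our component contains points $\langle\beta,t\rangle$ with $\beta\in\Br$, $h(\beta)\in tU_2$ and $t$ arbitrarily large.

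Let $\langle\beta,t\rangle$ and $\langle\beta',t'\rangle$ be two such points. By Lemma~\ref{L:follow}(4), the first is joined to a point $\langle\beta'',t'\rangle$ with $h(\beta'')=h(\beta')$. Thus $\ker h\cap\Gamma$ acts transitively on $\pi_0(\cL_f)$.

If $(g,n)\neq(2,1)$, write $\beta'=\beta''\sigma_1\cdots\sigma_k$, where the $\sigma_i$ are among the chosen generators of $\ker h\cap\Gamma$ and their inverses. Following the loop of $\sigma_i$ does not change the value of $h$. So we can follow all $k$ loops in turn, however large $k$ is, and we arrive at $\langle\beta',t'\rangle$. Hence $\cL_f$ is connected.

By Proposition~\ref{P:ray}, two points of $L_f(\rho)$ that are joined in $\cL_f$ are joined in $L_f(\rho)$. The theorem follows in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:transfer}]
A finite index subgroup of $\Mod$ preserves $f$ modulo $r$. Since $h(\Br)=r\Lambda$, each of its elements can be corrected by a braid to preserve $f$. So $\Gamma_f$ has finite index.

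The map $\hol_f$ is $\Mod[f]$-equivariant. By Theorem~\ref{T:main}, each fiber $L_f(\rho)$ with $\rho\neq0$ is nonempty, and all its components have the same image in $\mathcal D$. This proves (a). The preimage in $\Teich$ of the corresponding leaf is $\hol_f^{-1}(\Gamma_f\rho)$.

Away from the proper analytic subset $L_f(0)$, the map $\hol_f$ is a submersion. By Moore's theorem \cite{Mo}, the lattice $\Gamma_f$ acts ergodically on $V\setminus\{0\}$. This proves (c).

If $\rho$ is a multiple of an integral class, then $\Gamma_f\rho$ is closed in $V$, so the leaf is closed. Otherwise its orbit under $\Sp(2g,\Z)$ is dense in $V$, by Dani and Raghavan \cite{DR}. Finitely many translates of $\overline{\Gamma_f\rho}$ then cover $V$, so this closed invariant set has interior. By ergodicity it is all of $V$. Since submersions are open, the leaf is dense. This proves (b).
\end{proof}

\end{document}
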